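\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathbb P}
\newcommand{\oo}{\mathcal O}

\begin{document}

\centerline{\large\bf RATIONAL POINTS OUTSIDE THIN SETS}
\centerline{\large\bf ON FANO VARIETIES OVER FUNCTION FIELDS}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

We show that the thin set version of Manin's conjecture is false over every global function field.

\medskip

Let $p$ be a prime, let $Q>1$ be a power of $p$ and let $n\geq3$. We consider two smooth hypersurfaces defined over $\F_p$. The first is
$$X\subset\p^n\times\p^n:\qquad \sum_{i=0}^n x_iy_i^Q=0.$$
It is a $\p^{n-1}$-bundle over the second factor, hence rational, and it is homogeneous under $SL_{n+1}$ with non-reduced stabilizer. Its anticanonical bundle is $\oo(n,n+1-Q)$, so it is Fano when $Q\leq n$. For the second, choose $\varepsilon\in\{0,1\}$, put $N=2n+1+\varepsilon$, and let
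$$Y\subset\p^N:\qquad \sum_{i=0}^n\bigl(x_i^Qy_i+x_iy_i^Q\bigr)+\varepsilon z^{Q+1}=0,$$
the coordinate $z$ being absent if $\varepsilon=0$. Over $\F_{Q^2}$ it is isomorphic to the Fermat hypersurface of degree $Q+1$. It has Picard rank one and anticanonical bundle $\oo(N-Q)$, so it is Fano when $Q<N$.

Let $K$ be a global function field of characteristic $p$, and let $H(x)=\prod_v\max_i|x_i|_v$ be the usual height on projective space. The anticanonical heights are
$$H_X(x,y)=H(x)^nH(y)^{n+1-Q}\qquad\text{and}\qquad H_Y=H^{N-Q}.$$
A set of $K$-points of an integral variety $V$ is \emph{thin} if it is contained in $\pi(W(K))$ for a morphism of finite type $\pi:W\to V$ whose generic fibre is finite (possibly empty) and has no $K(V)$-point. We allow $\pi$ to be inseparable. Our main result is the following.

\begin{theo}\label{main}
Let $K$ be any global function field of characteristic $p$.

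{\rm(i)} Suppose $Q\leq n$. For every thin set $Z\subset X(K)$ there is $c>0$ such that, for all large $B$,
$$\#\{P\in X(K)\setminus Z:\ H_X(P)\leq B\}\ \geq\ c\,B^{(n-1)/(n+1-Q)}.$$

{\rm(ii)} Suppose $Q<N$. For every thin set $Z\subset Y(K)$ there is $c>0$ such that, for all large $B$,
$$\#\{P\in Y(K)\setminus Z:\ H_Y(P)\leq B\}\ \geq\ c\,B^{(n-1)/(N-Q)}.$$
\end{theo}

Manin's conjecture \cite{FMT,BM} predicts that, outside an exceptional set, a Fano variety of Picard rank $\rho$ has about $B(\log B)^{\rho-1}$ rational points of anticanonical height at most $B$. V.~Batyrev and Yu.~Tschinkel \cite{BT} showed that the exceptional set cannot always be taken Zariski closed, and E.~Peyre \cite{PeyreThin} proposed to take it thin. Theorem \ref{main} contradicts even the upper bound $B^{1+o(1)}$ that this would imply, and it does so over every finite extension of $K$.

Indeed, the exponent in (i) exceeds $1$ whenever $Q\geq3$, and it equals $Q-1$ for $n=Q$. The smallest example is the fivefold $\sum_{i=0}^3x_iy_i^3=0$ in characteristic $3$, with exponent $2$. For $N=Q+1$ and $Q\geq7$, the exponent in (ii) is $\lfloor Q/2\rfloor-1$. In each characteristic the exponent can therefore be arbitrarily large, even in Picard rank one.

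\medskip

To prove Theorem \ref{main}, we look at the vectors $x$ whose coordinates span a space of dimension two over the subfield $K^Q$ of $Q$-th powers. They give rise to linear spaces of dimension $n-2$ in $X$ and in $Y$, and each of these spaces has too many points. The total space of this family dominates the variety by an inseparable map. The point is that this map factors through no non-trivial generically finite cover (Section \ref{linear}). The preimage of a thin set is then thin, and it can be avoided by finitely many local conditions (Section \ref{thin}).

Over $K=\F_q(t)$ we also determine what is left on $X$ when the accumulating fibres of the first projection are removed. Let $X^\circ\subset X(K)$ be the set of points such that $x_0,\dots,x_n$ span $K$ over $K^Q$. Let $\zeta(s)=(1-q^{-s})^{-1}(1-q^{1-s})^{-1}$, and put
$$m=n+1-Q,\qquad \tau=\frac{q^{2n+1}}{(q-1)^2\zeta(n)\zeta(n+1)},\qquad
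\Pi(d)=\tau\sum_{\substack{a,b\geq0\\ na+mb\leq d}}q^{na+mb}.$$
Here $\tau$ is the Tamagawa number of $X$. The sum $\Pi(d)$, which has order $dq^d$, is the number of points of height at most $q^d$ predicted by Manin and Peyre.

\begin{theo}\label{second}
Let $K=\F_q(t)$ and $Q\leq n$. As $d\to\infty$,
$$\#\{P\in X^\circ:\ H_X(P)\leq q^d\}\ \sim\
\begin{cases}\Pi(d)&\text{if }Q<n,\\ \Pi(d)/(n+1)&\text{if }Q=n.\end{cases}$$
\end{theo}

So the expected order of growth returns after the removal of an explicit set, which is not thin if $Q\geq3$. When $Q=n$, the constant is still not the expected one.

\begin{rema}
(i) Over function fields, Manin's conjecture holds for flag varieties with reduced stabilizer, by work of K.~F.~Lai and K.~M.~Yeung \cite{LY} and of E.~Peyre \cite{PeyreFlag}. In characteristic zero, B.~Lehmann, A.~K.~Sengupta and S.~Tanimoto \cite{LST} proved that the geometrically defined exceptional set is thin. Our linear spaces show that this has no analogue in characteristic $p$.

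(ii) The closest earlier examples that we know are those of R.~Beheshti, B.~Lehmann, E.~Riedl and S.~Tanimoto \cite{BLRT}. They found weak del Pezzo surfaces over $\F_2(t)$ and $\F_3(t)$ whose exceptional sets are Zariski dense. The excess points they exhibit come from generically finite covers, which the definition above allows one to remove. See \cite{LT} for a recent account of the conjecture in characteristic $p$.

(iii) The use of special fibres of a fibration goes back to \cite{BT}. The variety $X$ appears in the work of N.~Lauritzen and A.~P.~Rao \cite{LR} on Kodaira vanishing. The field extension of Section \ref{field} is a form of a classical example of S.~Mac Lane \cite{ML}. The change of variables used for $Y$ is a variant of the one in T.~Shioda's proof of unirationality \cite{Sh}.
\end{rema}

\section{Thin sets}\label{thin}

This section collects three general facts. We fix $t\in K\setminus K^p$ and write $\partial=d/dt$. The kernel of $\partial$ on $K$ is $K^p$, and $\partial$ extends to a derivation of each completion $K_v$.

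\begin{lemm}\label{pull}
Let $\psi:V'\to V$ be a dominant morphism of integral $K$-varieties such that $K(V)$ is algebraically closed in $K(V')$. If $Z\subset V(K)$ is thin, then so is $\psi^{-1}(Z)\subset V'(K)$.
\end{lemm}

\begin{proof}
Choose $\pi:W\to V$ as in the definition. Then $\psi^{-1}(Z)$ lies in the image of $(W\times_VV')(K)$, and the generic fibre of $W\times_VV'\to V'$ is finite. A $K(V')$-point of this fibre would give a $K(V)$-embedding into $K(V')$ of a residue field of the generic fibre of $\pi$. That field is finite over $K(V)$, so it would equal $K(V)$. This is excluded by the choice of $\pi$.
\end{proof}

For separable covers the next lemma is well known, see \cite[\S3.5]{Serre}.

\begin{lemm}\label{local}
Let $Z\subset\A^M(K)$ be thin. There are distinct places $v_1,\dots,v_r$ and non-empty open sets $U_j\subset K_{v_j}^M$ such that no point of $Z$ belongs to all the $U_j$.
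\end{lemm}

\begin{proof}
Write $\xi=(\xi_1,\dots,\xi_M)$ for the coordinates and choose $\pi:W\to\A^M$ as in the definition. The function field of a dominant component of $W_{\rm red}$ is a non-trivial finite extension of $K(\xi)$. It contains an element $\theta\notin K(\xi)$ which is separable over $K(\xi)$ or satisfies $\theta^p\in K(\xi)$. After multiplying $\theta$ by a polynomial, its minimal polynomial lies in $K[\xi][T]$. The locus where $\theta$ is not regular has dimension less than $M$.

Hence $Z$ is contained in the union of a hypersurface and of finitely many sets
$$Z_R=\{\xi\in K^M:\ R(\xi,T)\text{ has a root in }K\},$$
where $R\in K[\xi][T]$ is monic and irreducible of degree at least $2$, and is either separable or of the form $T^p-g(\xi)$. It suffices to show that, for infinitely many $v$, each of these sets misses a non-empty open subset of $K_v^M$. We can then use a different place for each set.

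This is clear for the hypersurface. Since $R$ is monic and $K_v$ is locally compact, the set of $\xi\in K_v^M$ for which $R(\xi,T)$ has no root in $K_v$ is open. We must show that it is non-empty for infinitely many $v$.

Suppose that $R$ is separable. Hilbert's irreducibility theorem holds over $K$ \cite[Chapter 13]{FJ}, so there is $\xi\in K^M$ with $R(\xi,T)$ irreducible and separable. Its Galois group is transitive on the roots, so it contains an element fixing none of them. By Chebotarev's theorem \cite[Chapter 6]{FJ}, there are infinitely many $v$ such that $R(\xi,T)$ has no root in $K_v$.

Suppose that $R=T^p-g$. Let $g^\partial$ be obtained by applying $\partial$ to the coefficients of $g$. As $g$ is not a $p$-th power, $g^\partial$ and the partial derivatives $g_1,\dots,g_M$ of $g$ are not all zero. If $\xi=\alpha+t\beta$ with $\alpha,\beta\in(K^p)^M$, then
$$\partial(g(\xi))=g^\partial(\xi)+\sum_ig_i(\xi)\beta_i.$$
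The pairs $(\xi,\beta)$ so obtained are Zariski dense in $\A^{2M}$, so this is non-zero for one of them. Then $g(\xi)$ is not a $p$-th power in any $K_v$.
\end{proof}

\begin{lemm}\label{count}
Let $k\geq1$, let $v_1,\dots,v_r$ be distinct places, and let $U_j\subset K_{v_j}^k$ be non-empty open sets. For large $T$, the number of $w\in K^k$ which belong to all the $U_j$ and satisfy $H(1:w)\leq T$ is $\gg T^{k+1}$.
\end{lemm}

\begin{proof}
We use Schanuel's theorem for function fields \cite{Wan}: the number of points of $\p^k(K)$ of height at most $T$ has order $T^{k+1}$.

View $U=\prod_jU_j$ as an open subset of the compact space $\prod_j\p^k(K_{v_j})$. The group $\prod_jGL_{k+1}(K_{v_j})$ acts transitively on this space, and $GL_{k+1}(K)$ is dense in it by weak approximation. So the space is covered by finitely many sets $\gamma^{-1}U$ with $\gamma\in GL_{k+1}(K)$. Each of these $\gamma$ changes heights by a bounded factor, and the lemma follows.
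\end{proof}

\section{Linear spaces}\label{linear}

\subsection{A field extension}\label{field}

We describe the extension to which Lemma \ref{pull} will be applied. For a field $F$ finitely generated over $\F_p$, let $\Omega_F=\Omega_{F/\F_p}$. The dimension of $\Omega_F$ is the transcendence degree of $F$ over $\F_p$, and $df=0$ if and only if $f\in F^p$.

\begin{prop}\label{closed}
Let $\lambda$ and $(x_i)_{i\in I}$ be elements of $F$ whose differentials are linearly independent in $\Omega_F$. Let $E=F(u_i,v_i:i\in I)$, where the $v_i$ are algebraically independent over $F$ and
$$x_i=u_i^Q+\lambda v_i^Q\qquad(i\in I).$$
Then $F$ is algebraically closed in $E$.
\end{prop}

\begin{proof}
Suppose that $\theta\in E\setminus F$ is algebraic over $F$. The field $E$ is purely inseparable over $F(v_i:i\in I)$, in which $F$ is algebraically closed. So $\theta$ is purely inseparable over $F$. Replacing $\theta$ by a power, we may assume that $f=\theta^p$ lies in $F\setminus F^p$.

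Complete $d\lambda$ and the $dx_i$ to a basis of $\Omega_F$ by differentials $dw_j$, and write
$$df=f_\lambda\,d\lambda+\sum_{i\in I}f_i\,dx_i+\sum_jg_j\,dw_j$$
with coefficients in $F$, not all zero. In $\Omega_E$ we have $dx_i=v_i^Q\,d\lambda$. Thus $\Omega_E$ is spanned by $d\lambda$, the $dw_j$, the $du_i$ and the $dv_i$. Their number is the transcendence degree of $E$, so they form a basis. As $f$ is a $p$-th power in $E$, we obtain in $\Omega_E$
$$0=\Bigl(f_\lambda+\sum_{i\in I}f_iv_i^Q\Bigr)d\lambda+\sum_jg_j\,dw_j.$$
Hence the $g_j$ vanish. Since the $v_i$ are algebraically independent over $F$, so do $f_\lambda$ and the $f_i$. This is a contradiction.
\end{proof}

\subsection{The families}

\begin{prop}\label{family}
Let $V$ be $X$ or $Y$, viewed over $K$. There are a non-empty open subset $S$ of an affine space and a dominant morphism $\psi:S\times\A^{n-2}\to V$ with the following properties.

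{\rm(i)} The field $K(V)$ is algebraically closed in $K(S\times\A^{n-2})$.

{\rm(ii)} For each $s\in S(K)$, the map $w\mapsto\psi(s,w)$ is injective and its coordinates are polynomials of degree at most one in $w$. If $V=X$, its $x$-coordinates do not depend on $w$.
\end{prop}

\begin{proof}
In both cases we put $F=K(V)$, form the field $E$ of Proposition \ref{closed}, and show that $E$ is purely transcendental over $K$.

\smallskip
\emph{The variety $X$.} Take the chart $x_0=y_2=1$ and put $\lambda=x_1$. The equation gives
$$x_2=-y_0^Q-\lambda y_1^Q-\sum_{i\geq3}x_iy_i^Q.$$
So $F$ is the field of rational functions over $K$ in the $2n-1$ variables $\lambda$, $y_0$, $y_1$ and $x_i,y_i$ for $3\leq i\leq n$. Apply Proposition \ref{closed} with $I=\{3,\dots,n\}$. In $E$, put
$$u_2=-y_0-\sum_{i\geq3}u_iy_i,\qquad v_2=-y_1-\sum_{i\geq3}v_iy_i.$$
Then $x_2=u_2^Q+\lambda v_2^Q$, and $E$ is generated over $K$ by
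$$s=(\lambda,u_2,\dots,u_n,v_2,\dots,v_n)\qquad\text{and}\qquad w=(y_3,\dots,y_n).$$
These are $3n-3$ elements. The transcendence degree of $E$ over $K$ is $(2n-1)+(n-2)=3n-3$, so they are algebraically independent. Take $S=\A^{2n-1}$. The inclusion $F\subset E$ is induced by the morphism
\begin{align*}
x&=(1:\lambda:u_2^Q+\lambda v_2^Q:\dots:u_n^Q+\lambda v_n^Q),\\
y&=\Bigl(-u_2-\sum_{i\geq3}u_iy_i\ :\ -v_2-\sum_{i\geq3}v_iy_i\ :\ 1:y_3:\dots:y_n\Bigr),
\end{align*}
which satisfies (ii).

\smallskip
\emph{The variety $Y$.} Take the chart $x_0=1$ and put $\lambda=x_1$. The derivative of the equation with respect to $y_0$ is $1$. So $F$ is a finite separable extension of the field of rational functions in the affine coordinates other than $y_0$, and $dx_1,\dots,dx_n$ are linearly independent in $\Omega_F$. Apply Proposition \ref{closed} with $I=\{2,\dots,n\}$. In $E$, put
$$s_0=y_0+\sum_{i\geq2}u_iy_i,\qquad s_1=y_1+\sum_{i\geq2}v_iy_i,\qquad
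e_i=(u_i^Q+\lambda v_i^Q)^Q-u_i-\lambda^Qv_i.$$
We have
$$\sum_{i=0}^nx_iy_i^Q=s_0^Q+\lambda s_1^Q,\qquad
\sum_{i=0}^nx_i^Qy_i=s_0+\lambda^Qs_1+\sum_{i\geq2}e_iy_i.$$
The equation of $Y$ therefore becomes
\begin{equation}\label{lin}
\sum_{i\geq2}e_iy_i+s_0+\lambda^Qs_1+s_0^Q+\lambda s_1^Q+\varepsilon z^{Q+1}=0.
\end{equation}
The elements $\lambda,u_2,v_2$ are algebraically independent over $K$, because $\lambda,x_2,v_2$ are. So $e_2\neq0$, and (\ref{lin}) can be solved for $y_2$. It follows that $E$ is generated over $K$ by
$$s=(\lambda,u_2,\dots,u_n,v_2,\dots,v_n,s_0,s_1,z)\qquad\text{and}\qquad w=(y_3,\dots,y_n),$$
with $z$ omitted if $\varepsilon=0$. These are $3n-1+\varepsilon$ elements. This number is the transcendence degree $(N-1)+(n-1)$ of $E$ over $K$, so they are algebraically independent.

Let $S$ be the open set $e_2\neq0$ in the affine space with coordinates $s$. The inclusion $F\subset E$ is induced by a morphism on $S\times\A^{n-2}$. For fixed $s$, the coordinates $x_i$ and $z$ are constant. By (\ref{lin}), $y_2$ has degree at most one in $w$, and then so do $y_0$ and $y_1$. This gives (ii).
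\end{proof}

\subsection{The lower bound}

We can now prove Theorem \ref{main}. Let $V$ be $X$ or $Y$, and put $\iota=n+1-Q$ or $\iota=N-Q$ accordingly. Let $Z\subset V(K)$ be thin, and let $\psi$ be as in Proposition \ref{family}, with $S$ open in $\A^l$.

By Lemma \ref{pull}, the union $Z'$ of $\psi^{-1}(Z)$ and of the $K$-points of $(\A^l\setminus S)\times\A^{n-2}$ is thin in $\A^l\times\A^{n-2}$. Apply Lemma \ref{local} to $Z'$. After shrinking, each of the open sets it provides is a product $U_j'\times U_j''$. By weak approximation there is $s\in K^l$ which belongs to all the $U_j'$. We fix it.

If $w\in K^{n-2}$ belongs to all the $U_j''$, then $(s,w)\notin Z'$. So $s\in S(K)$ and $\psi(s,w)\notin Z$. By Proposition \ref{family}(ii), these points $\psi(s,w)$ are distinct, and there is a constant $C$ such that
$$H_V(\psi(s,w))\leq C\,H(1:w)^\iota.$$
Lemma \ref{count}, with $k=n-2$ and $T=(B/C)^{1/\iota}$, gives $\gg B^{(n-1)/\iota}$ such points of height at most $B$. This proves Theorem \ref{main}. \qed

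\section{The remaining points}

This section proves Theorem \ref{second}. We take $K=\F_q(t)$ and $Q\leq n$. Implied constants depend only on $n$ and $q$. The letters $D,D'$ denote effective divisors on $\p^1$ over $\F_q$, and $\mu$ is the M\"obius function. Thus $\zeta(s)=\sum_Dq^{-s\deg D}$ for $s>1$.

\subsection{A bilinear system}

The elements $1,t,\dots,t^{Q-1}$ form a basis of $K$ over $K^Q$. Write
$$x_i=\sum_{j=0}^{Q-1}t^j\xi_{ji}^Q,\qquad \Xi=(\xi_{ji}).$$
The equation of $X$ is equivalent to $\Xi y=0$. The rank $\ell$ of $\Xi$ is the dimension of the $K^Q$-span of the $x_i$. So the $K$-points of $X$ above $x$ form a linear space of dimension $n-\ell$. If $\ell<Q$, the number of them with height at most $B$ has order $B^{(n+1-\ell)/m}$, and this exponent exceeds $1$. The set $X^\circ$ is the complement of these fibres.

Let $\nu(a,b)\,q^{na+mb}$ be the number of points of $X^\circ$ with $H(x)=q^a$ and $H(y)=q^b$. All counting functions below are zero when an argument is negative. We shall compare $\nu(a,b)$ with $\tau$. Since $X$ is a $\p^{n-1}$-bundle over $\p^n$, we have
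$$\tau=\frac{q^{\dim X}}{(1-q^{-1})^2}\prod_v(1-q_v^{-1})^2\,\frac{\#X(\F_{q_v})}{q_v^{\dim X}},$$
where $q_v$ is the order of the residue field at $v$. This is the Tamagawa number of $X$.

Identify $H^0(\oo(a))$ with the polynomials of degree at most $a$. If $a<Q-1$, such polynomials cannot span $K$ over $K^Q$, so we assume $a\geq Q-1$. The condition $x_i\in H^0(\oo(a))$ means that $\xi_{ji}\in H^0(\oo(a_j))$ for all $j$, where $a_j=\lfloor(a-j)/Q\rfloor$. Put
$$\mathcal V=\bigoplus_{j=0}^{Q-1}\oo(a_j),\qquad \alpha=\lfloor a/Q\rfloor.$$
Then $\alpha-1\leq a_j\leq\alpha$, and $h^0(\mathcal V)=a+1$, $h^1(\mathcal V)=0$, $\deg\mathcal V=a+1-Q$. The vectors $x\in H^0(\oo(a))^{n+1}$ are in bijection with the maps $\Xi:\oo^{n+1}\to\mathcal V$. We call $x$ \emph{spanning} if $\Xi$ has generic rank $Q$.

\begin{lemm}\label{rank}
Let $\mathcal A$ and $\mathcal B$ be vector bundles of rank at most $n+1$ on $\p^1$, and let $e\geq1$. Suppose that all line bundle summands of $\mathcal A^\vee\otimes\mathcal B$ have degree at least $e-1$. Then the proportion of maps $\mathcal A\to\mathcal B$ whose generic rank is not maximal is $O(q^{-e})$.
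\end{lemm}

\begin{proof}
Evaluation at a closed point of degree $e$ is a surjection onto a space of matrices over $\F_{q^e}$. The proportion of these matrices whose rank is not maximal is $O(q^{-e})$.
\end{proof}

\subsection{Fixing $y$}

\begin{prop}\label{fixy}
The function $\nu$ is bounded. Moreover $\nu(a,b)\to\tau$ when $b\geq1$ and $na-Qb\to+\infty$.
\end{prop}

\begin{proof}
Let $\nu_1(a,b)\,q^{na+mb}$ be the number of solutions $(x,y)$ where $x\in H^0(\oo(a))^{n+1}$ is a spanning vector and $y\in\p^n(K)$ has height $q^b$. Removing the divisor of common zeros of the $x_i$ gives
$$\nu(a,b)=\frac1{q-1}\sum_D\mu(D)\,q^{-n\deg D}\,\nu_1(a-\deg D,b).$$
By dominated convergence, it suffices to show that $\nu_1$ is bounded and that, in the stated range,
\begin{equation}\label{limit}
\nu_1(a,b)\longrightarrow\frac{q^{2n+1}}{(q-1)\zeta(n+1)}.
\end{equation}

Let $\mathcal M$ be the kernel of $y:\oo^{n+1}\to\oo(b)$. Write $\mathcal M\simeq\bigoplus_{i=1}^n\oo(-c_i)$, where $0\leq c_1\leq\dots\leq c_n$ and $\sum c_i=b$. We call $c$ the type of $y$, and we put
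$$\delta(c)=\sum_{i<j}(c_j-c_i).$$
The point $y$ is determined by the subbundle $\mathcal M\subset\oo^{n+1}$. There are $q^{(n+1)(b+n)}$ maps $\mathcal M\to\oo^{n+1}$, and $\#{\rm Aut}\,\mathcal M\gg\#{\rm End}\,\mathcal M\geq q^{\delta(c)}$. Hence
\begin{equation}\label{types}
\#\{y\text{ of type }c\}\ll q^{(n+1)b-\delta(c)}.
\end{equation}

For fixed $y$, the spanning solutions $x$ correspond to the injective maps of sheaves $\mathcal V^\vee\to\mathcal M$. Let $k$ be the number of indices with $c_i\leq\alpha$. An injective map exists only if $k\geq Q$. Moreover
$$\chi(\mathcal V\otimes\mathcal M)=n(a+1)-Qb,\qquad
h^1(\mathcal V\otimes\mathcal M)\leq Q\sum_{j>k}(c_j-\alpha).$$
So only the types with $k\geq Q$ contribute to $\nu_1(a,b)$, and each contributes $O(q^{-\eta(c)})$, where
$$\eta(c)=\delta(c)-Q\sum_{j>k}(c_j-\alpha).$$
If $k=n$, then $\eta(c)=\delta(c)\geq c_n-c_1$. If $Q\leq k<n$, write $c_j-c_i=(c_j-\alpha)+(\alpha-c_i)$ for $i\leq k<j$. This gives
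\begin{equation}\label{eta}
\eta(c)\geq(\alpha-c_1)+(c_n-c_{k+1}).
\end{equation}
In both cases $\eta(c)\geq0$. As $\sum c_i=b$ is fixed, there are $O((h+1)^n)$ types with $k\geq Q$ and $\eta(c)\leq h$. Hence $\nu_1$ is bounded. Furthermore, the types with $\eta(c)>h$ contribute $O(\epsilon_h)$ uniformly in $a$ and $b$, where $\epsilon_h=\sum_{i>h}(i+1)^nq^{-i}$.

Now fix $h$ and let $na-Qb\to+\infty$, so that $\alpha-b/n\to+\infty$. If $Q\leq k<n$ and $\eta(c)\leq h$, then (\ref{eta}) gives $b\geq n(\alpha-h)$, which is eventually false. So the types with $k\geq Q$ and $\eta(c)\leq h$ are eventually exactly those with $\delta(c)\leq h$. For these types $\alpha-c_n\to+\infty$. Thus $h^1(\mathcal V\otimes\mathcal M)=0$, and by Lemma \ref{rank} each such $y$ has $(1+o(1))\,q^{n(a+1)-Qb}$ spanning solutions.

For $b\geq1$, M\"obius inversion shows that the number of points of $\p^n(K)$ of height $q^b$ is
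$$\frac{q^{(n+1)(b+1)}}{(q-1)\zeta(n+1)}.$$
By (\ref{types}), the proportion of them with $\delta(c)>h$ is $O(\epsilon_h)$. Letting $h\to\infty$ proves (\ref{limit}).
\end{proof}

\subsection{Fixing $x$}

The range not covered by Proposition \ref{fixy} is treated by duality, as in the circle method.

\begin{prop}\label{fixx}
Suppose $m\geq2$. Then $\nu(a,b)\to\tau$ when $a\to+\infty$ and $mb-a\to+\infty$.
\end{prop}

\begin{proof}
Let $\nu_2(a,b)\,q^{na+mb}$ be the number of solutions $(x,y)$ where $x\in H^0(\oo(a))^{n+1}$ is spanning and $y\in H^0(\oo(b))^{n+1}$ is non-zero. Then
$$\nu_2(a,b)=(q-1)^2\sum_{D,D'}q^{-n\deg D-m\deg D'}\,\nu(a-\deg D,\,b-\deg D').$$
Since $\nu$ is bounded and $m\geq2$, the function $\nu_2$ is bounded. By M\"obius inversion and dominated convergence, it suffices to show that $\nu_2(a,b)\to q^{2n+1}\zeta(m)/\zeta(n+1)$.

Each $\Xi$ induces a linear map $H^0(\oo(b))^{n+1}\to H^0(\mathcal V(b))$. The two spaces have dimensions $(n+1)(b+1)$ and $a+1+Qb$. So the order of the kernel is $q^{mb+n-a}$ times the number of linear forms $\phi$ on $H^0(\mathcal V(b))$ which vanish on the image.

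For a linear form $\phi$, consider the map
$$L_\phi:H^0(\mathcal V)\to H^0(\oo(b))^\vee,\qquad \sigma\mapsto\bigl(f\mapsto\phi(f\sigma)\bigr).$$
Then $\phi$ vanishes on the image if and only if the $n+1$ columns of $\Xi$ lie in $\ker L_\phi$. Let $\omega(\phi)$ be the proportion of maps $\Xi$ which have this property and have generic rank $Q$. There are $q^{(n+1)(a+1)}$ maps $\Xi$ in all. After discarding the solutions with $y=0$, we obtain
$$\nu_2(a,b)=q^{2n+1}\sum_\phi\omega(\phi)+O(q^{a-mb}).$$
It remains to show that $\sum_\phi\omega(\phi)\to\zeta(m)/\zeta(n+1)$.

If $L_\phi$ is surjective, then $\omega(\phi)\leq q^{-(n+1)(b+1)}$. There are at most $q^{a+1+Qb}$ such forms, so they contribute $O(q^{a-mb})$.

If $L_\phi$ is not surjective, then $\phi$ vanishes on $fH^0(\mathcal V)$ for some non-zero $f\in H^0(\oo(b))$. Since $H^1(\mathcal V)=0$, the form $\phi$ factors through restriction to the divisor of $f$. It is therefore induced by a pair $(D,\kappa)$ with $\deg D\leq b$, where $\kappa$ is a linear form on $H^0(\mathcal V(b)|_D)$ which factors through no smaller divisor. For any $D$, let $J(D)$ be the number of such $\kappa$. Then $\sum_{D'\leq D}J(D')=q^{Q\deg D}$, so
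\begin{equation}\label{series}
\sum_DJ(D)\,q^{-(n+1)\deg D}=\frac{\zeta(n+1-Q)}{\zeta(n+1)}=\frac{\zeta(m)}{\zeta(n+1)}.
\end{equation}

Let $\mathcal V_\kappa\subset\mathcal V$ be the preimage of the largest $\oo_D$-submodule of $\mathcal V|_D$ whose twist by $\oo(b)$ is killed by $\kappa$. The quotient $\mathcal V/\mathcal V_\kappa$ is dual to the cyclic module $\oo_D\kappa$. This module is faithful, by the minimality of $D$, so the quotient has dimension $\deg D$ over $\F_q$. As $H^0(\oo(b))$ surjects onto $H^0(\oo(b)|_D)$, we have $\ker L_\phi=H^0(\mathcal V_\kappa)$.

If $\omega(\phi)\neq0$, then $\mathcal V_\kappa$ is generically generated by its global sections. On $\p^1$ this forces $H^1(\mathcal V_\kappa)=0$. So $\ker L_\phi$ has codimension $\deg D$ in $H^0(\mathcal V)$, and
$$\omega(\phi)\leq q^{-(n+1)\deg D}.$$
By (\ref{series}), the upper limit of $\sum_\phi\omega(\phi)$ is at most $\zeta(m)/\zeta(n+1)$.

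Conversely, fix $h$. When $a$ and $b$ are large, the pairs $(D,\kappa)$ with $\deg D\leq h$ induce distinct forms $\phi$. They satisfy $H^1(\mathcal V_\kappa)=0$, because $\mathcal V_\kappa\supset\mathcal V(-D)$. By Lemma \ref{rank}, the proportion of maps $\Xi$ of generic rank less than $Q$ tends to zero. So $\omega(\phi)=q^{-(n+1)\deg D}+o(1)$ for each of these forms. Letting $h\to\infty$ in (\ref{series}) gives the matching lower limit.
\end{proof}

\subsection{The asymptotic formula}

Suppose first that $Q<n$, that is, $m\geq2$. We have
$$(na-Qb)+n(mb-a)=(nm-Q)\,b,\qquad nm-Q>0.$$
So, as $\min(a,b)\to\infty$, the larger of $na-Qb$ and $mb-a$ tends to $+\infty$. Propositions \ref{fixy} and \ref{fixx} then give $\nu(a,b)\to\tau$. When $d'$ is a large multiple of $\gcd(n,m)$, the number of pairs $a,b\geq0$ with $na+mb=d'$ has order $d'$. At most $2h$ of them satisfy $\min(a,b)<h$. Since $\nu$ is bounded, its average over these pairs tends to $\tau$.

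Suppose now that $Q=n$, that is, $m=1$. For a point of $X^\circ$, the kernel of $\Xi:\oo^{n+1}\to\mathcal V$ is the line bundle $\oo(-b)$ defined by $y$. Hence $b\leq\deg\mathcal V\leq a$, and $\nu(a,b)=0$ for $b>a$. By Proposition \ref{fixy}, we have $\nu(a,b)\to\tau$ when $b\geq1$ and $a-b\to+\infty$. On the segment $na+b=d'$, the integer $a$ runs over $[0,d'/n]$, and $b\leq a$ means $a\geq d'/(n+1)$. The average of $\nu$ over this segment therefore tends to $\tau/(n+1)$.

In both cases, summing over $d'\leq d$ with the weights $q^{d'}$ gives Theorem \ref{second}. \qed

\end{document}
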